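\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bh}{\mathbf h}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\avg}{\operatorname{avg}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{On the trilinear Hilbert transform with generic slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The second order commutator of Christ and Journ\'e is an average, over the slopes $\alpha$, of the trilinear singular integrals
\[
T_\alpha(f_1,f_2,f_3)(x)=p.v.\int_{\R^d}K(t)f_1(x-\alpha_1t)f_2(x-\alpha_2t)f_3(x-\alpha_3t)\,dt.
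\]
We prove that $T_\alpha$ itself is bounded, in every dimension, whenever the cross-ratio of $0,\alpha_1,\alpha_2,\alpha_3$ has finite transcendence type. In particular, the trilinear Hilbert transform is bounded for almost every choice of slopes.
\end{abstract}

\maketitle

\section{Introduction and Main Result}

Let $d\ge1$ and let $K$ be a tempered distribution on $\R^d$ whose Fourier transform is a bounded function satisfying
\begin{equation}\label{mikhlin}
|\partial^\beta\widehat K(\xi)|\le C_\beta|\xi|^{-|\beta|},\qquad \xi\ne0,
\end{equation}
for every multi-index $\beta$. For distinct nonzero real numbers $\alpha_1,\alpha_2,\alpha_3$ and $f_i\in C_c^\infty(\R^d)$, define
\[
T_\alpha(f_1,f_2,f_3)(x):=\Big\langle K,\ t\mapsto\prod_{i=1}^3f_i(x-\alpha_it)\Big\rangle .
\]
When $d=1$ and $K=p.v.\,1/t$, this is the trilinear Hilbert transform.

These operators are the constituents of the second order $d$-commutator. If $m_a(x,y)$ is the mean of $a$ over the segment from $x$ to $y$, then
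\[
p.v.\int K(x-y)m_{a_1}(x,y)m_{a_2}(x,y)f(y)\,dy=\int_0^1\!\!\int_0^1T_{(\alpha_1,\alpha_2,1)}(a_1,a_2,f)(x)\,d\alpha_1d\alpha_2 .
\]
The $L^p$ theory of $d$-commutators is due to Christ and Journ\'e \cite{CJ} and to Seeger, Smart and Street \cite{SSS}. The weak type $(1,1)$ bound in the first order was proved by Grafakos and Honz\'ik \cite{GH} in the plane and by Seeger \cite{Se} in general. Bhojak, Kundu and Shrivastava \cite{BKS} extended it to maximal truncations, and Lai \cite{Lai} to all orders. Each of these arguments depends on the smoothing produced by the integration in the slopes.

The question whether the integrand is already bounded goes back to Calder\'on. For the first order commutator on the line it concerns the bilinear Hilbert transform, and Lacey and Thiele \cite{LT} answered it. The second order is the first case excluded by the rank condition of Muscalu, Tao and Thiele \cite{MTT}, and $T_\alpha$ has a symmetry under quadratic modulations. For arbitrary slopes, Tao \cite{Tao} and Durcik, Kova\v c and Thiele \cite{DKT} improved the trivial logarithmic bound for the truncated transform, but their bounds still grow with the number of scales. Recently, OpenAI \cite{OAI} proved the $L^3\times L^3\times L^3\to L^1$ estimate on the line for the slopes $(1,2,3)$, and Hu \cite{Hu} enlarged the range of exponents for that operator. We know of no earlier boundedness result for slopes with irrational cross-ratio.

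\subsection{Main result}
For $P\in\Z[z]\setminus\{0\}$, let $t(P):=1+\deg P+\log H(P)$, where $H(P)$ is the largest modulus of a coefficient. A real number $\lambda$ has \emph{finite type} if there is $\tau>0$ such that
\begin{equation}\label{type}
|P(\lambda)|\ge\exp(-\tau\,t(P)^\tau)\qquad\text{for all }P\in\Z[z]\setminus\{0\}.
\end{equation}
This property is preserved by M\"obius maps with rational coefficients.

\begin{theorem}\label{main}
Let $d\ge1$ and let $K$ satisfy \eqref{mikhlin}. Suppose that the cross-ratio
\[
\lambda=\frac{\alpha_1(\alpha_3-\alpha_2)}{\alpha_2(\alpha_3-\alpha_1)}
\]
has finite type. If $2<p_1,p_2,p_3<\infty$ and $\frac1r=\frac1{p_1}+\frac1{p_2}+\frac1{p_3}>\frac12$, then
\[
\|T_\alpha(f_1,f_2,f_3)\|_{L^r(\R^d)}\le C\prod_{i=1}^3\|f_i\|_{L^{p_i}(\R^d)}.
\]
\end{theorem}

There are at most $e^{Ck^2}$ polynomials with $t(P)\le k$, and each satisfies $|P|\le e^{-k^4}$ on a set of measure at most $2ke^{-k^3}$. Hence almost every real number has finite type. So do $\pi$ and $e$; see \cite{Wa}. This gives the following consequence.

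\begin{coro}
For almost every $\alpha\in\R^3$, and for instance for $\alpha=(1,2,\pi)$, the trilinear Hilbert transform is bounded in the range of Theorem \ref{main}. In particular, it maps $L^3\times L^3\times L^3$ to $L^1$.
\end{coro}

Algebraic and Liouville cross-ratios are not covered, so the theorem neither contains nor uses \cite{OAI}. The constant depends on $\alpha$, and we do not treat maximal truncations.

\subsection{Methodology of proof of Theorem \ref{main}}
The hypothesis \eqref{type} is used once, in a sum-product statement (Lemma \ref{SP}). It says that a set which is nearly closed under both $x+y$ and $x+\lambda y$ has a large part which is dense in an ellipsoid. The argument then runs as follows.
\begin{enumerate}
\item We apply Lemma \ref{SP} in phase space. This shows that the single scale form can be large only if each function correlates with a Gaussian having a quadratic phase (Proposition \ref{inverse}).
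\item On each dyadic cube we approximate the functions by sums of chirps $e^{iQ}$, with $Q$ quadratic, by penalized least squares. The approximations at accuracy $2^{-m}$ have square summable increments. We telescope in $m$.
\item On most cubes, which we call quiet, three approximants cannot interact. The remaining terms are paraproducts, and they gain a factor $\exp(-m^c)$ from step (1).
\item On the other cubes we count resonant quadruples of chirps. Two chirps determine the other two, which gives a bound polynomial in $m$. A second application of Lemma \ref{SP} improves it to $\exp(-m^c)$.
\end{enumerate}

Several ideas come from earlier work. The count in step (4) is the borderline case of the one in \cite{MTT}. Quadratic phases enter time-frequency analysis in the work of Lie \cite{Lie}, and step (1) is modelled on the argument of Gowers \cite{Go}. Christ \cite{Ch} observed that single scale trilinear estimates depend on the arithmetic of the slopes. Lemma \ref{SP} is a continuous relative of results on transcendental dilates by Konyagin and \L aba \cite{KL}, Sanders \cite{Sa1}, and Conlon and Lim \cite{CL}. Its proof uses Freiman theory as in \cite{Sa1}, rank reduction as in \cite{TV}, and an induced endomorphism of a lattice as in Krachun and Petrov \cite{KP}.

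Throughout, we put $\alpha_4=0$ and $x_i=x-\alpha_it$. Any two of the $x_i$ are coordinates on $\R^{2d}$. All cross-ratios of the four slopes have finite type, so the four indices play symmetric roles. The constants $C,c>0$ may change from line to line. For $M\ge3$, we write $M^*$ for any quantity of the form $\exp((\log M)^C)$.

\section{A single scale inverse theorem}

The following lemma is proved in Section \ref{sec:SP}.

\begin{lemma}\label{SP}
Let $\lambda$ have finite type, and let $k\ge1$, $M\ge3$ and $\mu>0$. Suppose that $X,Y,Z,Z'\subset\R^k$ are Borel sets of measure at most $M\mu$, and that
\[
|\{(x,y)\in X\times Y:\ x+y\in Z,\ x+\lambda y\in Z'\}|\ge\mu^2/M .
\]
Then there is an ellipsoid $E$ with $|E|\le M^*\mu$ and $|X\cap E|\ge\mu/M^*$.
\end{lemma}

By a \emph{Gaussian} we mean a function $\gamma$ such that $|\gamma|^2$ is a normal probability density on $\R^d$ and the phase of $\gamma$ is a real polynomial of degree at most two.

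\begin{proposition}\label{inverse}
Suppose that $\|f_i\|_2\le1$ for $i=1,\dots,4$, and that
\[
\Big|\iint\prod_{i=1}^4f_i(x_i)\,dx\,dt\Big|\ge\frac1M .
\]
Then for each $i$ there is a Gaussian $\gamma$ with $|\langle f_i,\gamma\rangle|\ge1/M^*$.
\end{proposition}

\begin{proof}
For $z=(h,\xi)\in\R^{2d}$, let
\[
Af(z):=\int f(x+h/2)\overline{f(x-h/2)}e^{-2\pi ix\cdot\xi}\,dx .
\]
We use standard properties of this function \cite{Fo}. First, $\|Af\|_\infty=\|Af\|_2=\|f\|_2^2$. Second, a symplectic linear change of the variable $z$ is implemented by a unitary operator which preserves Gaussians. Third, if $\gamma_z$ denotes the phase space translates of the standard Gaussian and $H(z)=|\langle f,\gamma_z\rangle|^2$, then
\begin{equation}\label{husimi}
\int|Af(z)|^2e^{-\pi|z-z_0|^2}dz=\int H(z)H(z+z_0)\,dz\le\|f\|_2^2\sup H .
\end{equation}

By symmetry it suffices to treat $f_3$. After dilating the four functions, the form is a constant multiple of $\iint f_1(x)f_2(y)F(x,y)\,dx\,dy$, where
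\[
F(x,y)=f_3(x+y)f_4(x+\lambda y)
\]
and $\lambda$ is one of the cross-ratios. Write the singular value decomposition $F=\sum\sigma_ju_j\otimes v_j$. Then $\sigma_1\gtrsim1/M$. The operators $\sum\sigma_j^2\langle\cdot,u_j\rangle u_j$ and $\sum\sigma_j^2\langle\cdot,v_j\rangle v_j$ are the partial traces of $\langle\cdot,F\rangle F$. Testing their tensor product on $F$ and using Moyal's formula, we get
\[
\sum\sigma_j^6=\int AF(h_1,0,\xi_1,0)\,AF(0,h_2,0,\xi_2)\,\overline{AF(h_1,h_2,\xi_1,\xi_2)}\,dh\,d\xi .
\]
Put $z=(h_1,\lambda\xi_1)$ and $z'=(h_2,-\xi_2)$. A change of variables gives
\[
|AF|=cB_3(z+z')B_4(z+\lambda z'),
\]
where $B_3(h,\xi)=|Af_3(h,\frac{\xi}{\lambda-1})|$ and $B_4(h,\xi)=|Af_4(h,\frac{\xi}{\lambda(1-\lambda)})|$. Hence, with $B_1(z)=B_3(z)B_4(z)$ and $B_2(z')=B_3(z')B_4(\lambda z')$,
\[
M^{-6}\lesssim\iint B_1(z)B_2(z')B_3(z+z')B_4(z+\lambda z')\,dz\,dz' .
\]
All the $B_i$ are at most $1$. Moreover, $B_1,B_2$ are bounded in $L^1$ and $B_3,B_4$ are bounded in $L^2$. So the region where one of the four factors is at most $\theta$ contributes $O(\theta)$. Take $\theta=cM^{-6}$ and apply Lemma \ref{SP}, with $\mu=1$, to the sets $\{B_i>\theta\}$. Since $B_3\ge B_1$, we obtain an ellipsoid $E$ with
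\[
|E|\le M^*,\qquad\int_E|Af_3|^2\ge1/M^*.
\]

By Williamson's normal form we may assume that $E$ is a translate of $\{\sum_j|z_j|^2/r_j\le1\}$, where $z_j=(h_j,\xi_j)\in\R^2$. For fixed $z_j$, the integral of $|Af_3|^2$ in the other variables is at most $1$, by Minkowski's inequality and Moyal's formula. Thus every $r_j\ge1/M^*$. The volume bound then gives $r_j\le M^*$ for all $j$. So $E$ is covered by $M^*$ unit balls, and \eqref{husimi} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection*{Reduction to a local estimate}
A Littlewood--Paley decomposition gives
\[
K=\sum_{j\in\Z}2^{-jd}(\Delta^2\Phi_j)(2^{-j}\cdot),
\]
with $\{\Phi_j\}$ bounded in the Schwartz class. Cut $\Phi_j$ into pieces supported in $|t|\le2^n$, and move the $n$-th piece to the scale $j+n$. We may therefore assume that the $\Phi_j$ are supported in the unit ball and bounded in every $C^N$.

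The operator $\nabla_i:=\nabla_t+\alpha_i\nabla_x$ annihilates functions of $x_i$. If $\sum_{\nu\in\Z^d}\chi(x-\nu)=1$ with $\chi\in C_c^\infty$, then
\[
\Delta^2\Phi_j(t)=\sum_\nu(\nabla_1\cdot\nabla_2)(\nabla_3\cdot\nabla_4)[\chi(x-\nu)\Phi_j(t)] .
\]
Every ball lies in a cube of comparable size from one of $3^d$ shifted dyadic grids. Hence $\int T_\alpha(f_1,f_2,f_3)f_4$ is a sum, over these grids, of expressions $\sum_J|J|\Lambda_J(f_1,\dots,f_4)$, where
\[
\Lambda_J(f_1,\dots,f_4):=|J|^{-2}\iint w_J(x,t)\prod_{i=1}^4f_i(x_i)\,dx\,dt .
\]
Here $w_J$ is supported where all $x_i\in J$, it satisfies $|\partial^\beta w_J|\lesssim\ell(J)^{-|\beta|}$, and
\begin{equation}\label{cancel}
\text{$w_J$ has integral zero over every fibre $\{x_i=y\}$, for $i=1,\dots,4$.}
\end{equation}
We fix one grid. We write $\|\cdot\|_J$ and $\langle\cdot,\cdot\rangle_J$ for the norm and inner product of $L^2(J,dx/|J|)$, and $\langle f\rangle_{p,J}$ for the $L^p$ average. By Cauchy--Schwarz, $|\Lambda_J(h_1,\dots,h_4)|\lesssim\prod\|h_i\|_J$.

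\begin{proposition}\label{local}
Let $p>2$ and $\langle f_i\rangle_{p,J_0}\le1$ for $i=1,\dots,4$. There is a family of \emph{bad} subcubes of $J_0$, whose union has measure at most $|J_0|/2$, such that
\[
\sum_{J\ \mathrm{good}}|J|\,|\Lambda_J(f_1,\dots,f_4)|\lesssim|J_0| .
\]
Here a subcube of $J_0$ is \emph{good} if it is contained in no bad cube.
\end{proposition}

This implies the theorem in the usual way; compare \cite{CDO}. We iterate the proposition on the maximal bad cubes. This bounds any finite sum $\sum|J||\Lambda_J|$ by a constant times
\[
\sum_{J\in\mathcal F}|J|\prod_{i=1}^4\langle f_i\rangle_{p,J},
\]
where the cubes $J\in\mathcal F$ contain pairwise disjoint sets of measure $|J|/2$.

Choose $2<p<\min p_i$ with $1/r>1-1/p$, and normalize $\|f_i\|_{p_i}=1$. Let $\mathcal M_p$ be the $L^p$ maximal function. Given a set $E$ of finite measure, let $E'$ be the subset where $\mathcal M_pf_i\le C|E|^{-1/p_i}$ for $i\le3$. For large $C$ we have $|E'|\ge|E|/2$. If $|f_4|\le1_{E'}$, only cubes meeting $E'$ contribute, and so
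\[
\Big|\int T_\alpha(f_1,f_2,f_3)f_4\Big|\lesssim\int\mathcal M_pf_4\prod_{i=1}^3\min(\mathcal M_pf_i,|E|^{-1/p_i})\lesssim|E|^{1-1/r}.
\]
The last step is H\"older's inequality with exponents $q_i\ge p_i$ for $i\le3$ and $q_4>p$. This is the weak type estimate. The set of exponents is open, so multilinear interpolation \cite{GK} gives Theorem \ref{main}.

It remains to prove Proposition \ref{local}. A \emph{chain} is a finite sequence of good cubes which starts at $J_0$, each cube being a child of the previous one. For $a_J\ge0$, the sum $\sum_{J\ \mathrm{good}}|J|a_J$ is at most $|J_0|$ times the supremum of $\sum a_J$ over chains.

\subsection*{Chirps}
Let $\cP$ be the space of real polynomials of degree at most two which vanish at the origin. For $Q\in\cP$, put $e_Q:=e^{iQ}$ and $|Q|_J:=\ell(J)\sup_J|\nabla Q|$. By van der Corput's lemma \cite[Proposition 2.1]{SW},
\begin{equation}\label{vdc}
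|\langle\psi,e_Q\rangle_J|\lesssim(\|\psi\|_\infty+\ell(J)\|\nabla\psi\|_\infty)\,|Q|_J^{-1/2}.
\end{equation}

Fix an index $i$ and a triple $\bQ=(Q_j)_{j\ne i}$. In the coordinates $y=x_i$ and $t$, the product of the three chirps has the phase
\[
\Psi(y,t)=\sum_{j\ne i}Q_j(y+(\alpha_i-\alpha_j)t).
\]
If the $i$-th function is $h$ and the others are the $e_{Q_j}$, then $\Lambda_J=|J|^{-1}\int_JhT_{\bQ}$, where $T_{\bQ}(y)=|J|^{-1}\int w_Je^{i\Psi}dt$. Define
\[
\delta_J(\bQ):=\ell(J)\sup_{y\in J,\,|t|\le\ell(J)}|\nabla_t\Psi|,\qquad\omega(\delta):=\min(\delta,\delta^{-1/4}).
\]
The function $\delta_J$ is a seminorm in $\bQ$, and
\begin{equation}\label{defect}
\Big|\sum_{j\ne i}(\alpha_i-\alpha_j)Q_j\Big|_J\le\delta_J(\bQ)\lesssim\sum_{j\ne i}|Q_j|_J .
\end{equation}

\begin{lemma}\label{triple}
Let $\delta=\delta_J(\bQ)$. Then $\|T_{\bQ}\|_J\lesssim\omega(\delta)$. Moreover, $T_{\bQ}=\psi\prod_{j\ne i}e_{Q_j}$ on $J$, with $|\psi|\lesssim1$ and $\ell(J)|\nabla\psi|\lesssim1+\delta$.
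\end{lemma}

\begin{proof}
The quadratic polynomial $\Psi(y,t)-\Psi(y,0)$ is $O(\delta)$ for $y\in J$ and $|t|\lesssim\ell(J)$. Hence its gradient there is $O(\delta/\ell(J))$. This proves the second assertion, and together with \eqref{cancel} it gives $|T_{\bQ}|\lesssim\delta$.

For some $t_0$, a component of $\ell(J)\nabla_t\Psi(y,t_0)$ is an affine function of $y$ whose supremum on $J$ is comparable to $\delta$. It exceeds $\delta^{1/2}$ in modulus outside a set of measure $O(\delta^{-1/2}|J|)$. Outside this set, \eqref{vdc} gives $|T_{\bQ}|\lesssim\delta^{-1/4}$.
\end{proof}

For a pair of chirps, say in the slots $3$ and $4$, the matrix of the mixed term in $(x_1,x_2)$ is symmetric. We can therefore write
\begin{equation}\label{pair}
Q_3(x_3)+Q_4(x_4)=P_1(x_1)+P_2(x_2)+q(x_1-x_2),
\end{equation}
with $P_1,P_2\in\cP$ and a quadratic form $q$. We call $P_1$ and $P_2$ the \emph{completions} of the pair, and we put $b_J(Q_3,Q_4):=\ell(J)^2\|q\|$.

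Each of $|Q|_J$, $\delta_J$ and $b_J$ is at least halved when $J$ is replaced by a child. Thus, along a chain and for $R\ge2$, any such quantity $\delta$ satisfies
\begin{equation}\label{geom}
\#\{J:\delta\in[R^{-1},R]\}\lesssim\log R,\qquad\sum_{J:\,\delta\notin[R^{-1},R]}\omega(\delta)\lesssim R^{-1/4}.
\end{equation}

\subsection*{Least squares approximation}
Let $f\in L^2(J_0)$ and $0<\sigma\le1$. Suppose that each $J\subset J_0$ carries a finite list $\cL_J$ of elements of $\cP$, with repetitions allowed, which extends the list of its parent. Let $a_J$ minimize
\[
\Big\|f-\sum_{Q\in\cL_J}a(Q)e_Q\Big\|_J^2+\sigma^2\|a\|_{\ell^2}^2 .
\]
Let $\mathcal E_J$ be the minimum, and let $g_J:=\sum a_J(Q)e_Q$. Then
\begin{equation}\label{normal}
\|f-g_J\|_J,\ \sigma\|a_J\|_{\ell^2}\le\|f\|_J,\qquad\langle f-g_J,e_Q\rangle_J=\sigma^2a_J(Q)\quad(Q\in\cL_J).
\end{equation}
Let $J'$ range over the descendants of $J$ of generation $n$, and put $g_{J,n}:=\sum_{J'}1_{J'}g_{J'}$. Evaluating the functional of $J'$ at $a_J$ and averaging, we obtain
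\[
\Delta_{J,n}^2:=\|g_{J,n}-g_J\|_J^2+\sigma^2\avg_{J'}\|a_{J'}-a_J\|_{\ell^2}^2=\mathcal E_J-\avg_{J'}\mathcal E_{J'} .
\]
Consequently,
\begin{equation}\label{increments}
\sum_{J\subset J_0}|J|\Delta_{J,n}^2\le n\int_{J_0}|f|^2 .
\end{equation}

For $f=f_i$ and $l\ge1$, take $\sigma=2^{-l}$ and construct lists $\cL^l_{i,J}$ from the top down. On $J$, start with the list of the parent, or with the empty list if $J=J_0$. As long as $|\langle f-g_J,e_Q\rangle_J|>2^{-l}$ for some $Q\in\cP$, append such a $Q$ and recompute $g_J$. Each step lowers $\mathcal E_J$ by at least $4^{-l}/2$. So the process stops, and the number of chirps added on cubes containing a given point has mean at most $2\cdot4^l$ over $J_0$.

We denote the resulting objects by $g^l_{i,J}$, $g^l_{i,J,n}$ and $\Delta^l_{i,J,n}$. For $l=0$ we take empty lists, so that these objects vanish. We omit the indices $i$ and $J$ when they are clear. By construction,
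\begin{equation}\label{resid}
|\langle f-g^l_J,e_Q\rangle_J|\le2^{-l}\qquad(J\subset J_0,\ Q\in\cP,\ l\ge1).
\end{equation}

Declare $J$ \emph{bad} if, for some $i$ and some $l,n\ge1$,
\[
\langle f_i\rangle_{p,J}>C_0,\quad\text{or}\quad\#\cL^l_{i,J}>C_0l^24^l,\quad\text{or}\quad\sum_{J\subset I\subset J_0}(\Delta^l_{i,I,n})^2>C_0l^2n^3 .
\]
By Chebyshev's inequality, the bad cubes cover at most half of $J_0$ when $C_0$ is large. Let $\cB^l_{i,J}$ be the union of the lists $\cL^l_{i,J}$ and $\cL^{l-1}_{i,J}$. On a good cube, $g^l$ and $g^{l-1}$ are sums of $O(l^24^l)$ chirps from $\cB^l$, and their coefficients have $\ell^1$ norm $O(2^{Cl})$.

Put $G^0:=0$. For $m\ge1$, put $G^m_J:=g^m_J$ if $\Delta^m_{J,m}\le2^{-m}$, and $G^m_J:=g^m_{J,m}$ otherwise. On good cubes, $\|G^m_J\|_J\lesssim1$.

Let $\varepsilon_m:=\exp(-m^{c_0})$, where $c_0>0$ is small. We call $h$ \emph{$m$-uniform} on $J$ if $|\Lambda_J|\lesssim\varepsilon_m$ whenever $h$ occupies one slot and the other three functions have norm at most $1$.

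\begin{lemma}\label{uniform}
If $J$ is good, then $f_i-G^m_{i,J}$ is $m$-uniform on $J$.
\end{lemma}

\begin{proof}
We may assume that $m\ge1$ and that $J$ is a unit cube. It suffices to treat $h=(f-g^m_{J,m})1_J$. Expand $w_J$ in a Fourier integral and absorb the exponentials into two of the functions. By Proposition \ref{inverse}, it is enough to show that $|\langle h,\gamma\rangle|\lesssim2^{-cm}$ for every Gaussian $\gamma$.

Suppose first that $|\gamma|^2$ has standard deviation at least $2^{-m/2}$ in every direction. Then $\|\nabla|\gamma|\|_2\lesssim2^{m/2}$. So, up to an error $O(2^{-m/2})$ in $L^2$, we may replace $|\gamma|$ by its averages on the subcubes of side $2^{-m}$. We then apply \eqref{resid} on each subcube.

Otherwise, all but $O(2^{-m/2})$ of the mass of $|\gamma|^2$ lies in a slab of width $2^{-m/4}$. The subcubes of side $2^{-m}$ meeting this slab form a set $U$ with $|U|\lesssim2^{-m/4}$. By \eqref{normal} and H\"older's inequality,
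\[
\|h\|_{L^2(U)}\le\|f\|_{L^2(U)}\lesssim|U|^{1/2-1/p}.\qedhere
\]
\end{proof}

\subsection*{The decomposition of the form}
Fix a good cube $J$, and put
\[
r^m_i:=f_i-G^m_i,\qquad U^m_i:=G^m_i-G^{m-1}_i=r_i^{m-1}-r_i^m .
\]
Let $D_m$ be the sum of the terms $\Lambda_J(\bh)$ in which $h_i\in\{G_i^m,r_i^m\}$ and at most one entry is of the first kind. Then $D_0=\Lambda_J(f_1,\dots,f_4)$, and $D_m\to0$ by Lemma \ref{uniform}. The difference $D_{m-1}-D_m$ is the sum of the terms $\Lambda_J(\bh)$ such that
\begin{equation}\label{pattern}
h_i\in\{G_i^{m-1},U_i^m,r_i^m\},\quad\text{with at most one $G^{m-1}$ and at most two $r^m$.}
\end{equation}
In each such term at least three entries are $(m-1)$-uniform, and at least one entry is a $U^m$. We fix $m$ and one of these patterns.

Let $R=2^{A_2m}$, where $A_2$ is a large constant. A good cube $J$ is \emph{quiet} if $G_i^m=g_i^m$ and $G_i^{m-1}=g_i^{m-1}$ for all $i$, and if none of the following numbers lies in $[R^{-1},R]$:
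\begin{itemize}
\item $\delta_J(\bQ)$, for triples taken from three of the lists $\cB^m_{i,J}$;
\item $b_J$, for pairs taken from two of these lists;
\item $|P-P'|_J$, for completions $P,P'$ of such pairs.
\end{itemize}
By \eqref{geom} and the definition of the bad cubes,
\begin{equation}\label{few}
\text{a chain contains $O(2^{Cm})$ cubes which are not quiet.}
\end{equation}

\begin{proposition}\label{quiet}
We have $\sum_{J\ \mathrm{quiet}}|J||\Lambda_J(\bh)|\lesssim\exp(-m^c)|J_0|$.
\end{proposition}

\begin{proposition}\label{loud}
The sum of $|\Lambda_J(\bh)|$ over the non-quiet cubes of any chain is $O(\exp(-m^c))$.
\end{proposition}

Summing these estimates over the patterns and over $m$ proves Proposition \ref{local}, and with it Theorem \ref{main}.

\section{Proof of Proposition \ref{quiet}}

On a quiet cube, $G^{m-1}$, $G^m$ and $U^m$ are sums of chirps from $\cB^m$. Consider a term with three such entries and a fourth entry of bounded norm. By Lemma \ref{triple} and \eqref{geom}, its sum over the quiet cubes of a chain is $O(2^{Cm}R^{-1/4})$. This is $O(2^{-m})$ for large $A_2$.

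Hence only the patterns with two entries $r^m$ remain, say in the slots $1$ and $2$. For the same reason we may replace these two entries by $f_1$ and $f_2$. We must therefore estimate $\Lambda_J(f_1,f_2,h_3,h_4)$, where $h_3,h_4$ are sums of chirps and one of them is $(m-1)$-uniform.

\subsection*{Estimates for a pair of chirps}
Let $B_J(F_1,F_2):=\Lambda_J(F_1,F_2,1,1)$. In the notation of \eqref{pair},
\begin{equation}\label{pairest}
\Lambda_J(F_1,F_2,e_{Q_3},e_{Q_4})=1_{b_J<1}B_J(F_1e_{P_1},F_2e_{P_2})+O\big(\omega(b_J)\|F_1\|_J\|F_2\|_J\big).
\end{equation}
For $b_J<1$ this holds because $|q(x_1-x_2)|\lesssim b_J$ on the support of $w_J$. For $b_J\ge1$, the estimate \eqref{vdc} and Schur's test bound the associated operator $TT^*$ by $O(b_J^{-1/2})$.

Let $E_{J,k}$ be the averaging operator on the descendants of $J$ of generation $k$. Put
\[
\osc_J^n(F):=\sum_{k\ge n}2^{-k}\|(E_{J,k+1}-E_{J,k})F\|_J,\qquad\osc_J:=\osc_J^0 .
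\]
By \eqref{cancel}, $B_J$ vanishes when either argument is constant. Expanding both arguments in martingale differences and using the smoothness of $w_J$, we get
\begin{equation}\label{Bosc}
|B_J(F_1,F_2)|\lesssim\osc_J(F_1)\osc_J(F_2).
\end{equation}
We also have
\begin{equation}\label{oscsum}
\sum_{J\subset I}|J|\osc_J^n(F)^2\lesssim4^{-n}\int_I|F|^2,\qquad\osc_J(e_Q)\lesssim\omega(|Q|_J).
\end{equation}
The first bound follows from orthogonality. The second is clear when $|Q|_J\le1$. When $|Q|_J>1$, it follows from $|E_{J,k}e_Q|\lesssim\min(1,2^k|Q|_J^{-1/2})$.

\subsection*{The main term}
For $i=1,2$, form the lists of the polynomials $-P_i$, where $P_i$ runs over the completions of the pairs in $\cB^m_{3,J}\times\cB^m_{4,J}$. Apply the least squares construction to $f_i$ with these lists and with $\sigma=2^{-n}$. Here $n=A_1m$, and $A_1$ is a large integer chosen before $A_2$. Denote the resulting objects by $\tilde g_{i,J}$, $\tilde a_{i,J}$ and $\tilde\Delta_{i,J,n}$, and put
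\[
v_i:=\tilde g_{i,J,n}-\tilde g_{i,J}.
\]
By uniformity and \eqref{increments},
\[
\sum_{J\ \mathrm{quiet}}|J||\Lambda_J(v_1,v_2,h_3,h_4)|\lesssim\varepsilon_{m-1}\sum_{J}|J|\|v_1\|_J\|v_2\|_J\lesssim n\,\varepsilon_{m-1}|J_0| .
\]

\subsection*{The error term}
It remains to compare $(f_1,f_2)$ with $(v_1,v_2)$. We expand $h_3$ and $h_4$ in chirps. The errors in \eqref{pairest} sum to $O(2^{Cm}R^{-1/4}|J_0|)$, by \eqref{geom}. For a fixed pair, put $F_i=f_ie_{P_i}$ and $V_i=v_ie_{P_i}$. By \eqref{Bosc},
\begin{equation}\label{diff}
|B_J(F_1,F_2)-B_J(V_1,V_2)|\lesssim\osc_J(F_1-V_1)\osc_J(F_2)+\|v_1\|_J\osc_J(F_2-V_2).
\end{equation}

Drop the index $i$, and write $F-V=H+\tilde g_Je_P$ with $H=(f-\tilde g_{J,n})e_P$. By \eqref{normal}, the mean of $H$ on a descendant $J'$ of generation $n$ is $\sigma^2\tilde a_{J'}(-P)$. So the terms with $k<n$ in $\osc_J(H)$ add up to $O(\sigma\tilde\Delta_{J,n})$. For the terms with $k\ge n$ we use $H=F-V-\tilde g_Je_P$. This gives
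\[
\osc_J(F-V)\lesssim2^{-n}\tilde\Delta_{J,n}+\osc_J^n(F)+2^{Cm+n}\sum_{P'}\omega(|P-P'|_J),
\]
where $P'$ runs over the completions in the same slot.

Each pair first appears in the lists at some good cube $I$, where $\int_I|f|^2\lesssim|I|$. The sum of $|I|$ over all pairs is $O(2^{Cm}|J_0|)$. We sum \eqref{diff} over the pairs and the quiet cubes, using Cauchy--Schwarz, \eqref{geom}, \eqref{increments} and \eqref{oscsum}. The total is
\[
O\big(2^{Cm}\,n\,(2^{-n}+2^nR^{-1/8})\,|J_0|\big),
\]
where $C$ does not depend on $A_1$ or $A_2$. This is $O(2^{-m}|J_0|)$ if we take first $A_1$ and then $A_2$ large. \qed

\section{Proof of Proposition \ref{loud}}

By \eqref{few} we may assume that $m$ is large. Fix a chain. In this section, $J$ ranges over its non-quiet cubes.

Let $L=m^{A_3}$, with $A_3$ so large that there are at most $2^L$ such cubes and that $\sum_J\varepsilon_L\le2^{-m}$. By Lemma \ref{uniform} we may replace each entry $r^m$ by $G^L-G^m$. Then every entry has the form
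\[
h_i=G_i^{n_i'}-G_i^{n_i},\qquad0\le n_i\le n_i'\le L.
\]
Three of the entries are $(m-1)$-uniform and have $n_i\ge m-1$.

Put $\rho=2^{A_4L}$ with $A_4$ large, and put $\rho_0=\rho^{1/10}$ and $\rho_1=\rho^{3/10}$. An error $O(2^{CL}\rho^{-c})$, with $C$ and $c$ independent of $A_4$, will be called \emph{negligible}. Such errors can be summed over all the cubes and chirps under consideration.

Join two members $Q,Q'$ of $\cB^l_{i,J}$ if $|Q-Q'|_J\le\rho$, and call the connected components \emph{clusters}. A cluster is \emph{tight} if its diameter is at most $1/\rho$, and \emph{loose} otherwise. Order the members of the list by their time of appearance, with a fixed rule for ties. Let $\cS^l_{i,J}$ consist of the earliest member of each tight cluster.

\begin{lemma}\label{layer}
For $1\le l\le L$ we can write $g^l_J-g^{l-1}_J=s^l_J+v^l_J$, where
\[
s^l_J=\sum_{Q\in\cS^l_J}\beta_J(Q)e_Q,\qquad|\beta_J(Q)|\lesssim2^{-l},\qquad\sum_J\|v^l_J\|_J^2\le L^C .
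\]
\end{lemma}

A triple $\bQ\in\cS^{l_2}_{2,J}\times\cS^{l_3}_{3,J}\times\cS^{l_4}_{4,J}$ is \emph{active} at $J$ if $\rho_0^{-1}\le\delta_J(\bQ)\le\rho_0$.

\begin{lemma}\label{count}
Let $l_1\ge0$ and $1\le l_2,l_3,l_4\le L$, with $\max(l_2,l_3,l_4)\ge m$. Consider a set of at most $L^C4^{l_1}$ labels, each carrying a polynomial $Q_1\in\cP$. Let $\mathcal I$ be a set of \emph{incidences} $(J,\text{label},\bQ)$ such that $\bQ$ is active at $J$,
\[
|Q_1+Q_2+Q_3+Q_4|_J\le\rho_1,
\]
and $(J,\bQ)$ determines the label. Then $\#\mathcal I\le\exp(-m^c)\,2^{l_1+l_2+l_3+l_4}$.
\end{lemma}

We prove the two lemmas in the next sections, and we now deduce the proposition. Put
\[
s_i:=\sum_{n_i<l\le n_i'}s_i^l,\qquad v_i:=h_i-s_i .
\]
Since $\|G^l-g^l\|_J\le\Delta^l_{J,l}$, Lemma \ref{layer} gives $\sum_J\|v_i\|_J^2\le L^C$. By inclusion and exclusion,
\begin{equation}\label{IE}
\Lambda_J(\bh)=\Lambda_J(s_1,\dots,s_4)+\sum_{i}\Lambda_J(v_i,(s_j)_{j\ne i})+\sum_{|S|\ge2}(-1)^{|S|}(|S|-1)\Lambda_J(v_S,h_{S^c}),
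\end{equation}
where $S$ runs over subsets of the four slots.

\subsection*{Terms with at least two entries $v_i$}
Write $\varepsilon=\varepsilon_{m-1}$. There are at most $L^C\varepsilon^{-2/3}$ cubes on which some $\|v_i\|_J$ exceeds $\varepsilon^{1/3}$. On these we use $|\Lambda_J(\bh)|\lesssim\varepsilon$ in place of \eqref{IE}. On the other cubes, the terms with $|S|\ge3$ add up to at most $L^C\varepsilon^{1/3}$. If $|S|=2$, one of the two remaining entries $h_j$ is uniform, so these terms add up to at most $L^C\varepsilon$. As $L$ is a power of $m$, all these contributions are acceptable.

\subsection*{Terms with at least three entries $s_i$}
By symmetry, and at the cost of a factor $L^4$, it suffices to estimate
\[
\sum_J|\Lambda_J(u_J,s_2^{l_2},s_3^{l_3},s_4^{l_4})|,\qquad u_J=s_{1,J}^{l_1}\ \text{ or }\ u_J=v_{1,J}.
\]
Here at least two of $l_2,l_3,l_4$ are at least $m$. Expand the last three entries in chirps. By Lemma \ref{triple}, the inactive triples are negligible. For an active triple,
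\[
T_{\bQ}=\psi\,e_{Q_2+Q_3+Q_4},\qquad|\psi|\lesssim1,\qquad\ell(J)|\nabla\psi|\lesssim\rho_0 .
\]

Suppose that $u_J=s_{1,J}^{l_1}$. By \eqref{vdc}, a chirp $Q_1\in\cS^{l_1}_{1,J}$ gives a negligible term unless $|Q_1+\dots+Q_4|_J\le\rho_1$. For given $(J,\bQ)$, at most one $Q_1$ has this property. Each remaining term is $O(2^{-l_1-\dots-l_4})$. Lemma \ref{count} applies, with the members of $\cB_1^{l_1}$ as labels.

Suppose that $u_J=v_{1,J}$. For each $J$, choose a maximal $\rho_1$-separated subset of the polynomials $-(Q_2+Q_3+Q_4)$ with $\bQ$ active. Assign each active triple to a point $Q_1$ of this subset within distance $\rho_1$. The labels are now the pairs $(J,Q_1)$. Let $W(J,Q_1)$ be the maximum of $|\langle u_J,\overline{T_{\bQ}}\rangle_J|$ over the triples assigned to $Q_1$.

Split the chosen subset into $O(1)$ classes, each of which is $3\rho_1$-separated. Within a class, the maximizing functions $T_{\bQ}$ have negligible inner products, by \eqref{vdc}. Bessel's inequality therefore gives
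\[
\sum_J\sum_{Q_1}W(J,Q_1)^2\lesssim\sum_J\|u_J\|_J^2\le L^C .
\]
The labels with $W\le2^{-10L}$ contribute $O(2^{-L})$ in total. The others fall into $O(L)$ classes indexed by $l_1\ge0$, in which $2^{-l_1}<W\le L^C2^{-l_1}$. Each class has at most $L^C4^{l_1}$ members, so Lemma \ref{count} applies again.

In both cases the sum is at most $L^C\exp(-m^c)$. This proves Proposition \ref{loud}. \qed

\section{Proof of Lemma \ref{layer}}

Put $u_J=g^l_J-g_J^{l-1}$. By \eqref{resid}, on every cube $I\subset J_0$ we have
\begin{equation}\label{flat}
\sup_Q|\langle u_I,e_Q\rangle_I|\lesssim2^{-l}(1+\|f\|_I).
\end{equation}
The factor $1+\|f\|_I$ is needed only when $l=1$.

For a cluster $\mathfrak c$ at $J$, let $u_{\mathfrak c}$ be the corresponding part of the sum defining $u_J$. By \eqref{vdc}, the inner products between different $u_{\mathfrak c}$ are negligible. If $\mathfrak c$ is tight with earliest member $Q$, then $u_{\mathfrak c}$ equals $\langle u_J,e_Q\rangle_Je_Q$ up to a negligible error. We therefore put $\beta_J(Q):=\langle u_J,e_Q\rangle_J$. It remains to estimate $v=\sum_{\mathfrak c\ \mathrm{loose}}u_{\mathfrak c}$.

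Let $\nu_J$ be the number of loose clusters, and let $n=3A_4L$. A cluster has diameter at most $\rho^2$ at $J$. So it has diameter at most $1/\rho$ at every descendant $J'$ of generation $n$. On $J'$, the function $u_{\mathfrak c}$ is then a multiple of a single chirp, up to a negligible error.

Put $u_{J,n}=g^l_{J,n}-g^{l-1}_{J,n}$. We apply \eqref{flat} on each $J'$ and average using Cauchy--Schwarz. Up to negligible errors, this gives
\[
|\langle u_{J,n},u_{\mathfrak c}\rangle_J|\lesssim2^{-l}\|u_{\mathfrak c}\|_J .
\]
Hence, again up to negligible errors,
\begin{align*}
\|v\|_J^2=\langle u_J,v\rangle_J&\lesssim\|u_J-u_{J,n}\|_J\|v\|_J+2^{-l}\sum_{\mathfrak c\ \mathrm{loose}}\|u_{\mathfrak c}\|_J\\
&\lesssim\big(\Delta^l_{J,n}+\Delta^{l-1}_{J,n}+2^{-l}\nu_J^{1/2}\big)\|v\|_J .
\end{align*}
The squares of the first two terms in the bracket sum to at most $L^C$ along the chain.

Along the chain the lists grow and the distances shrink. So each cluster is contained in a cluster of the next cube. The sets which occur as clusters are thus pairwise nested or disjoint, and there are $O(l^24^l)$ of them. Each of them is loose on at most $n$ cubes. Hence $\sum_J4^{-l}\nu_J\le L^C$, which completes the proof. \qed

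\section{Proof of Lemma \ref{count}}

Put $N_i=4^{l_i}$ and $M=\exp(m^c)$. We take $c$ so small that the quantities $M^*$ below are at most $2^m$. Since $m$ is large, every factor $L^C$ below is at most $M^{1/4}$. By \eqref{defect}, each incidence satisfies
\begin{equation}\label{relations}
\Big|\sum_{i=1}^4Q_i\Big|_J+\Big|\sum_{i=1}^4\alpha_iQ_i\Big|_J\lesssim\rho_1 .
\end{equation}
These relations persist on all later cubes of the chain.

\subsection*{Step 1: two entries occur together in $O(L)$ incidences}
Suppose that two incidences, at cubes $J\supset J'$ and with triples $\bQ$ and $\bQ'$, agree in two slots. By \eqref{relations}, $|Q_j-Q_j'|_{J'}\lesssim\rho_1$ for $j=2,3,4$. So $Q_j$ lies in the cluster of $Q_j'$ at $J'$. This cluster is tight, and hence $|Q_j-Q'_j|_{J'}\le1/\rho$. Consequently,
\[
\rho_0^{-1}\le\delta_{J'}(\bQ')\le\rho_0\,\ell(J')/\ell(J)+C/\rho .
\]
Thus $J'$ is within $O(L)$ generations of $J$. If $J'=J$, then $\bQ'=\bQ$ and the two incidences coincide. This proves the claim, and it follows that
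\[
\#\mathcal I\le L^C\min_{i\ne j}N_iN_j .
\]

If $\max N_i\ge M\min N_i$, the right side is at most $M^{-1/4}(\prod N_i)^{1/2}$, and we are done. Otherwise, let $N:=\max N_i\ge4^m$. Then $(\prod N_i)^{1/2}\ge N^2M^{-3/2}$, so it suffices to prove that $\#\mathcal I\le N^2/M^2$.

\subsection*{Step 2: division of the chain into blocks}
Let $j\in\{2,3,4\}$. A member of $\cB_j^{l_j}$ \emph{dies} at the first cube of the chain at which its cluster contains an earlier member. From its appearance until then it is \emph{alive}. The members alive at a cube are $\rho$-separated at that cube. The entries $Q_2,Q_3,Q_4$ of an incidence at $J$ are alive at $J$.

There are at most $L^CN$ deaths in all. So we can cut the chain into at most $M^5$ blocks of consecutive cubes, in such a way that at most $N/M^4$ deaths occur in each block after its first cube.

Consider the incidences for which two of $Q_2,Q_3,Q_4$ die in the block of the incidence. By Step 1, their number is at most
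\[
M^5L^C(N/M^4)^2\le\frac{N^2}{2M^2}.
\]
In every other incidence, two of these entries are still alive at the last cube of the block.

Suppose that $\#\mathcal I>N^2/M^2$. By Step 1 and the pigeonhole principle, there are a block, with last cube $J^*$, and slots $j\ne j'$ in $\{2,3,4\}$ with the following property. At least $N^2/M^8$ distinct pairs $(Q_j,Q_{j'})$ are alive at $J^*$ and belong to incidences in the block.

\subsection*{Step 3: application of Lemma \ref{SP}}
Identify $\cP$ with $\R^k$ so that $|\cdot|_{J^*}/\rho_1$ is comparable to the Euclidean norm. Let $i,i'$ be the other two slots, and put
\[
x=(\alpha_j-\alpha_{i'})Q_j,\qquad y=(\alpha_{j'}-\alpha_{i'})Q_{j'} .
\]
By \eqref{relations}, $x+y$ lies within $O(1)$ of a fixed multiple of $Q_i$. Likewise, $x+\lambda'y$ lies within $O(1)$ of a fixed multiple of $Q_{i'}$, where $\lambda'$ is a cross-ratio of the slopes.

Let $X$ and $Y$ be the unions of the unit balls about the points $x$ and $y$. The balls forming each of these sets have mutual distances $\gtrsim\rho/\rho_1$. Let $Z$ and $Z'$ be the unions of the balls of a large fixed radius about the multiples of the possible $Q_i$ and $Q_{i'}$. Lemma \ref{SP}, with $\mu=N$ and a power of $M$ in place of $M$, gives an ellipsoid $E$ with
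\[
|E|\le2^mN,\qquad|X\cap E|\ge2^{-m}N\ge2^m .
\]

In particular, $E$ meets two of the balls of $X$. So $E-E$ contains a segment of length $\gtrsim\rho/\rho_1$. Translating $X\cap E$ along this segment in steps of length $3$, we obtain $\gtrsim\rho/\rho_1$ disjoint copies inside $E+E-E$. Hence $\rho/\rho_1\lesssim4^m$, which is false. \qed

\section{Proof of Lemma \ref{SP}}\label{sec:SP}

A \emph{progression of rank $D$} is a set $S=\phi(G\cap B)\subset\R^k$, where
\begin{itemize}
\item $V\supset\R^k$ is a real vector space of dimension $k+D$;
\item $G\subset V$ is a closed cocompact subgroup with identity component $\R^k$;
\item $B\subset V$ is a symmetric convex body;
\item $\phi:V\to\R^k$ is linear and is the identity on $\R^k$.
\end{itemize}
By lowering the rank, we may always assume that $G\cap B$ spans $V$. The \emph{defect} of $S$ is
\[
\kappa(S):=\frac{|S|}{|S\cap\lambda^{-1}S|}.
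\]
With $n=k+D+1$, we write $a\lessapprox b$ for $a\le n^{Cn}b$.

The groups $H$ below, apart from discrete ones, have a copy of $\R^k$ as identity component. We let $\nu$ be the Haar measure which is Lebesgue measure on that copy; on discrete groups we use counting measure. We let $\vol_H$ be Lebesgue measure on the span of $H$, normalized so that $H$ has covolume one. For a symmetric convex body $B$ in this span, we use three standard facts (see \cite[Chapter 3]{TV}).
\begin{enumerate}
\item[(G1)] $\vol_H(B)\lessapprox\nu(H\cap B)$, and the reverse inequality holds if $H\cap B$ spans the space. Both follow by averaging over translates of $B/2$ and of a dilate of $B$, respectively.
\item[(G2)] Let $Z$ be a subspace which is spanned by $H\cap Z$ and meets the identity component of $H$ trivially. Let $\pi$ be the quotient map by $Z$. Then $\vol_H(B)$ and $\vol_{H\cap Z}(B\cap Z)\vol_{\pi H}(\pi B)$ are comparable in the sense of $\lessapprox$. This is the Rogers--Shephard inequality.
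\item[(G3)] For $t\ge1$, the set $H\cap tB$ is covered by $(Ct)^{Cn}$ translates of $H\cap B$.
\end{enumerate}
We also use Ruzsa's covering lemma: a set $X$ is covered by $|X+S|/|S|$ translates of $S-S$.

\begin{lemma}\label{rank}
Let $S$ be a progression with defect $\kappa$. Then one of the following holds.
\begin{enumerate}
\item[(a)] There is a progression $S'$ of lower rank such that $\kappa(S')\lessapprox\kappa$ and $|S'|\lessapprox\kappa|S|$, and $S$ is covered by $\lessapprox\kappa$ translates of $S'$.
\item[(b)] $S$ lies in a convex set of measure at most $\exp((n+\log\kappa)^C)|S|$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Z\subset\ker\phi$ is a nonzero subspace spanned by elements of $G$, then passing to $V/Z$ shows that $S_Z:=\phi(G\cap(B+Z))$ is a progression of lower rank. It contains $S$.

Suppose first that $\phi$ is not injective on $G\cap B$. Take a nonzero $z\in G\cap2B\cap\ker\phi$, and let $Z=\R z$. Then $S_Z\subset\phi(G\cap3B)$, and (a) follows from (G3).

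From now on $\phi$ is injective on $G\cap B$, so that $\nu(G\cap B)=|S|$. Let $W\subset V\times V$ be the span of
\[
\{(u,v)\in(G\cap B)^2:\ \phi(v)=\lambda\phi(u)\},
\]
and let $H=W\cap G^2$. The identity $\phi(v)=\lambda\phi(u)$ holds on all of $W$. The identity component of $H$ is $\{(y,\lambda y):y\in\R^k\}$, and $\nu(H\cap B^2)=|S|/\kappa$. By (G1),
\begin{equation}\label{relvol}
\vol_H(W\cap B^2)\gtrapprox|S|/\kappa .
\end{equation}
Let $\pi_1:W\to V$ be the projection onto the first factor.

\emph{Case 1: $U:=\pi_1W\ne V$.} Put $S'_t=\phi(G\cap U\cap tB)$ and $S'=S'_1$. Then $S'$ has lower rank, and
\[
T:=S\cap\lambda^{-1}S\subset S'\subset S .
\]
By Ruzsa's lemma and (G3), $S$ is covered by $\lessapprox|S|/|S'|\le\kappa$ translates of $S'_{1/2}$. Also $S'$ is covered by $\lessapprox1$ such translates. So there is $T_0\subset T$ with $|T_0|\gtrapprox|T||S'|/|S|$ such that each of $T_0$ and $\lambda T_0$ lies in a single translate of $S'_{1/2}$. Then $T_0-T_0\subset S'\cap\lambda^{-1}S'$. Hence $\kappa(S')\lessapprox\kappa$, and (a) holds.

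\emph{Case 2: $Z:=\{z:(0,z)\in W\}\ne\{0\}$.} We have $Z\subset\ker\phi$. Modulo the identity component of $H$, the space $W$ is a rational subspace of $(V/\R^k)^2$. It follows that $Z$ is spanned by $G\cap Z$. Put $\beta=\vol_{G\cap Z}(B\cap Z)$. By (G1) and (G2),
\[
|S_Z|\lessapprox|S|/\beta .
\]
Next, apply (G2) in $W$ to the subspace $\{0\}\times Z$, and use \eqref{relvol} and (G1). This shows that
\[
\nu\big(\pi_1H\cap\pi_1(W\cap B^2)\big)\gtrapprox\frac{|S|}{\kappa\beta}.
\]
If $u$ belongs to this set, then $u\in G\cap B$. Moreover, $(u,v)\in W$ for some $v\in G\cap(B+Z)$, so that $\lambda\phi(u)\in S_Z$. Hence $|S\cap\lambda^{-1}S_Z|\gtrapprox|S|/(\kappa\beta)$. This gives both $1/\beta\lessapprox\kappa$ and $\kappa(S_Z)\lessapprox\kappa$, so (a) holds with $S'=S_Z$.

\emph{Case 3: $W$ is the graph of a linear map $\Theta:V\to V$.} Then $\phi\Theta=\lambda\phi$. Let $q$ be the index of $G\cap\Theta^{-1}G$ in $G$, and let $B_1=B\cap\Theta^{-1}B$. By \eqref{relvol} and (G1),
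\[
\vol_G(B_1)/q\gtrapprox\vol_G(B)/\kappa .
\]
Thus $q\lessapprox\kappa$ and $\vol_G(B)\lessapprox\kappa\vol_G(B_1)$. If $u\in B$ has $B_1$-norm $t$, then $2B$ contains at least $t/3$ disjoint translates of $B_1$. It follows that $\Theta$ has norm at most $t$ with respect to $B$, for some $1\le t\lessapprox\kappa$.

Let $\bar\Theta$ be the map induced on $V/\R^k$. Since $q\bar\Theta$ preserves the lattice $G/\R^k$, the polynomial
\[
P(z):=\det(qz-q\bar\Theta)
\]
has integer coefficients. It has degree $D$ and height at most $(2qt)^D$. By the Cayley--Hamilton theorem, $P(\Theta)V\subset\R^k$. So for $u\in B$,
\[
P(\lambda)\phi(u)=\phi(P(\Theta)u)=P(\Theta)u\in\|P(\Theta)\|\,(B\cap\R^k).
\]
The convex set $B\cap\R^k$ is contained in $S$. The lower bound \eqref{type} for $|P(\lambda)|$ now gives (b).
\end{proof}

We now prove Lemma \ref{SP}. Consider the bipartite graph formed by the pairs $(x,y)$ in the hypothesis. We apply the graph form of the Balog--Szemer\'edi--Gowers theorem \cite[Section 6.4]{TV}, whose proof is the same for finite measure spaces. It gives compact sets $X'\subset X$ and $Y'\subset Y$, of measure at least $M^{-C}\mu$, with the following property: each $(x,y)\in X'\times Y'$ is joined by a set of paths $x,y',x',y$ of measure at least $M^{-C}\mu^2$.

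Writing $x+y=(x+y')-(x'+y')+(x'+y)$, and similarly for $x+\lambda y$, we get
\[
|X'+Y'|+|X'+\lambda Y'|\le M^C\mu .
\]
By the Pl\"unnecke--Ruzsa inequalities, any sum of a bounded number of the sets $\pm X'$ and $\pm\lambda^{-1}X'$ has measure at most $M^C\mu$.

Let $\eta>0$ be small, and let $A$ be the set of points of $\eta\Z^k$ within distance $\sqrt k\,\eta$ of $X'$. By compactness, $|A+A|\le M^C|A|$ for small $\eta$. Sanders \cite[Theorem 1.1]{Sa2} proved the following: if $A$ is a finite subset of a torsion-free abelian group and $|A+A|\le M|A|$, then $2A-2A$ contains a symmetric generalized arithmetic progression of rank at most $(\log M)^C$ and cardinality at least $|A|/M^*$.

Adding the cube $[-\eta/2,\eta/2]^k$ to the set given by this theorem, we obtain a progression $S_0=\phi(G\cap B)$ with $|S_0|\ge\mu/M^*$. It lies within $O(\eta)$ of $2X'-2X'$. Hence, for small $\eta$,
\[
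|X'+S_0|+|S_0+\lambda^{-1}S_0|\le M^C\mu .
\]
Let $S=\phi(G\cap2B)$, which contains $S_0-S_0$. Then $|S|\le M^*\mu$, and $X'$ is covered by $M^*$ translates of $S$. Moreover,
\[
|S\cap\lambda^{-1}S|\ge\frac{|S_0|\,|\lambda^{-1}S_0|}{|S_0+\lambda^{-1}S_0|}\ge\frac{\mu}{M^*},
\]
so $\kappa(S)\le M^*$.

We apply Lemma \ref{rank} repeatedly. Alternative (a) occurs at most $(\log M)^C$ times, and each time the defect grows by at most the factor $n^{Cn}\le M^*$. So the defects, and the total losses in measure and in covering number, all remain bounded by $M^*$. When (b) occurs, $X'$ is covered by $M^*$ translates of a convex set of measure at most $M^*\mu$. The pigeonhole principle and John's theorem give the required ellipsoid. \qed

\end{document}
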